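\documentclass[journal,onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\newtheoremstyle{mythm}{3pt}{3pt}{}{16pt}{\bfseries}{:}{.5em}{}
\theoremstyle{mythm}
\newtheorem{theorem}{Theorem}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{construction}{Construction}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}
\title{Coded Caching with Polynomial Subpacketization and Near-Optimal Load via Approximate Cartesian Products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The coded caching scheme of Maddah-Ali and Niesen (MN) serves $K$ users, each storing a fixed fraction $\mu$ of the library, at a load that stays bounded as $K$ grows. It requires each file to be cut into exponentially many packets, and it has been an open problem whether a bounded load is possible with polynomially many. We prove that it is, even when the load must be nearly optimal. For every $0<\mu<1$ and $\varepsilon>0$ there is a constant $C$ such that, for all large $K$, some placement delivery array (PDA) has memory ratio at most $\mu$, load at most $1+\varepsilon$ times the MN load, and subpacketization at most $K^C$. The PDA comes from an approximate version of the $K$-fold Cartesian product that has only polynomially many rows. The same construction answers a long-standing question on Ruzsa--Szemer\'edi graphs: for every $\gamma<1/4$ there are $n$-vertex graphs whose edges decompose into $n^{\Omega(1)}$ induced matchings of size $\lceil\gamma n\rceil$. The best bound in the literature, from 2002, is $n^{\Omega(1/\log\log n)}$.
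\end{abstract}

\section{Introduction}
In a $(K,M,N)$ caching system, a server holding $N$ files broadcasts to $K$ users, each of whom can store $M$ files. The caches are filled before the demands are known. The number $F$ of packets into which a file is cut is the {\em subpacketization}, and the worst-case length $R$ of the broadcast, measured in files, is the {\em load}. Write $\mu=M/N$. Maddah-Ali and Niesen (MN) \cite{MN} achieved the load
\begin{equation}\label{eq:MN}
R_{MN}=\frac{K(1-\mu)}{1+K\mu}
\end{equation}
whenever $K\mu$ is an integer. This tends to the constant $(1-\mu)/\mu$, and for $N\ge K$ no scheme with uncoded placement does better \cite{WTP,YMA}. However, the scheme needs $F={K\choose K\mu}$.

Much of the later work asks how far $F$ can be lowered when $\mu$ is fixed. Grouping the users \cite{SJTLD} gives polynomial $F$ at a load of order $K/\log K$. Yan et al. \cite{YCTC} introduced the placement delivery array (PDA), which describes both phases of a scheme in one array. Their schemes, and those from linear block codes \cite{TR}, save an exponential factor over the MN scheme. Wang, Cheng, Wan and Caire \cite{WCWC} built PDAs from Cartesian products of smaller ones and reached the load $(1-\mu)/\mu$ at every rational $\mu$, again with an exponential saving, but with $F$ still exponential in $K$.

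Shangguan, Zhang and Ge \cite{SZG} posed the problem of finding the least $F$ that permits a constant load. They showed that a PDA with constant load cannot have $F$ linear in $K$, and gave PDAs with constant load and subexponential $F$. Shanmugam, Tulino and Dimakis \cite{STD} used the graphs of \cite{AMS} to get $F=K$ at load $K^{\varepsilon}$. Many other schemes with small subpacketization are known, see for instance \cite{CKSB,WPCWC} and their references. To our knowledge, none combines a fixed memory ratio, a bounded load and polynomial $F$.

The same gap appears in extremal graph theory. An $(r,t)$ Ruzsa--Szemer\'edi (RS) graph \cite{RS} is a graph whose edges can be partitioned into $t$ induced matchings of size $r$. If each row of a PDA is joined to the integers that it contains, then each column becomes an induced matching. Hence a PDA with fixed memory ratio, bounded load and polynomial $F$ amounts to an $n$-vertex RS graph with $n^{\Omega(1)}$ matchings of linear size. Fischer et al. \cite{FLNRRS} constructed $n^{\Omega(1/\log\log n)}$ such matchings, and their size can be brought arbitrarily close to $n/4$ \cite{GKK}. This corresponds to $F=K^{O(\log\log K)}$, and it is the earlier result closest to ours. The known upper bounds on the number of matchings are of the form $n^{1-o(1)}$ \cite{FHS}; see \cite{LNNS} for a recent account. Table~\ref{tab} summarizes the situation.

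\begin{table}[ht]
\centering
\caption{PDA schemes for $K\to\infty$, with all other parameters fixed.}\label{tab}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|c|}
\hline
Scheme & Memory ratio & Load $R$ & Subpacketization $F$\\ \hline
MN scheme \cite{MN} & $\mu$ & $R_{MN}$ & ${K\choose K\mu}$\\ \hline
Scheme C in \cite{WCWC} & $z/q$ & $(q-z)/z$ & $z{q\choose z}^{K/q}$\\ \hline
Scheme in \cite{SZG} & $1-(1-1/q)^b$ & $(q-1)^b$ & $2^{\Theta(K^{1/b})}$\\ \hline
RS graphs of \cite{FLNRRS,GKK} & $1/2+\varepsilon$ & $1$ & $K^{O(\log\log K)}$\\ \hline
Scheme in \cite{STD} & $\le\mu$ & $K^{\varepsilon}$ & $K$\\ \hline
Theorem \ref{th:main} & $\le\mu$ & $\le(1+\varepsilon)R_{MN}$ & $K^{O(1)}$\\ \hline
\end{tabular}
\end{table}

\subsection{Contributions}
\begin{itemize}
\item {\bf A framework for constructing PDA.} We define an approximate Cartesian product, in which a small fraction of the entries may be erased, and show that every such product gives a PDA (Theorem~\ref{th:frame}). Our main technical result is that $K$-fold approximate products exist with polynomially many rows (Theorem~\ref{th:acp}).
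\item {\bf Polynomial subpacketization at near-optimal load.} For every memory ratio and every $\varepsilon>0$, the load $(1+\varepsilon)R_{MN}$ is achievable with $F\le K^C$, where $C$ does not depend on $K$ (Theorem~\ref{th:main}).
\item {\bf Polynomially many induced matchings of linear size.} For every $\gamma<1/4$ there are $(\lceil\gamma n\rceil,n^{\Omega(1)})$ RS graphs on $n$ vertices (Theorem~\ref{th:rs}). The constant $1/4$ is best possible by \cite{FHS}.
\end{itemize}

Section~\ref{sec:model} recalls the model. Section~\ref{sec:frame} presents the framework and the construction, Section~\ref{sec:app} derives the applications, and Section~\ref{sec:con} concludes. The lemmas of Section~\ref{sec:frame} are proved in the Appendices.

{\bf Notations:}
\begin{itemize}
\item $[a:b]=\{a,a+1,\ldots,b\}$, and $\mathbb{Z}_q$ is identified with $[0:q-1]$. Logarithms are to base $2$.
\item $a\pm b$ denotes a number in the interval $[a-b,a+b]$.
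\item $\|\cdot\|$ is the Euclidean norm of a vector or the operator norm of a linear map.
\item $\Tr_{Q/\ell}$ is the trace from the field $\FF_Q$ to its subfield $\FF_\ell$.
\item The distance between two distributions is their total variation distance.
\item We use Hoeffding's inequality in the following form. A sum of $s$ independent variables, each confined to an interval of length $a$, differs from its mean by more than $\tau$ with probability at most $2\exp(-2\tau^2/(sa^2))$.
\end{itemize}

\section{System Model}\label{sec:model}
An $F$-division scheme for the $(K,M,N)$ caching system operates as follows \cite{MN}.
\begin{itemize}
\item {\bf Placement phase:} Every file is cut into $F$ packets of equal size, and every user stores at most $MF$ packets, chosen independently of the demands.
\item {\bf Delivery phase:} Every user names one file. The server broadcasts at most $RF$ coded packets over an error-free link, and each user must recover its file from the broadcast and its cache.
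\end{itemize}

\begin{definition}(\cite{YCTC})\label{def:pda}
A $(K,F,Z,S)$ PDA is an $F\times K$ array $\mathbf{P}$ over $[1:S]\cup\{*\}$ with the following properties.
\begin{enumerate}
\item[{\bf C1:}] Every column contains exactly $Z$ stars.
\item[{\bf C2:}] Every integer of $[1:S]$ is used.
\item[{\bf C3:}] If two distinct positions $(j_1,c_1)$ and $(j_2,c_2)$ hold the same integer, then $\mathbf{P}(j_1,c_2)=\mathbf{P}(j_2,c_1)=*$. \hfill$\square$
\end{enumerate}
\end{definition}

User $c$ stores packet $j$ of every file when $\mathbf{P}(j,c)=*$. For each integer, the server sends the XOR of the requested packets at the positions holding that integer.

\begin{lemma}(\cite{YCTC})\label{lem:pda}
A $(K,F,Z,S)$ PDA yields, for every $N$, an $F$-division scheme for $K$ users with memory ratio $Z/F$ and load $S/F$. \hfill$\square$
\end{lemma}

\section{A Framework for Constructing PDA via Approximate Cartesian Product}\label{sec:frame}
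In the Cartesian product $\mathbb{Z}_q^K$, any coordinate can be shifted while all the others stay fixed. We relax this property by allowing an erasure symbol $\bot$.

\begin{definition}\label{def:acp}
A $(K,q,V,\delta)$ {\em approximate Cartesian product} is a pair of $V\times K$ arrays $\mathbf{A},\mathbf{B}$ over $\mathbb{Z}_q\cup\{\bot\}$ with the following property. For every $c\in[1:K]$ and $t\in[1:q-1]$ there is an injective map $\sigma_{c,t}$, from a set of at least $(1-\delta)V$ row indices of $\mathbf{A}$ to the row indices of $\mathbf{B}$, such that whenever $y=\sigma_{c,t}(x)$:
\begin{enumerate}
\item[{\bf A1:}] $\mathbf{A}(x,c)\ne\bot$ and $\mathbf{B}(y,c)=\mathbf{A}(x,c)+t$;
\item[{\bf A2:}] for every $c'\ne c$, either $\mathbf{A}(x,c')=\mathbf{B}(y,c')$ or one of these two entries is $\bot$. \hfill$\square$
\end{enumerate}
\end{definition}

The two theorems of this section are stated next. They are proved in Sections~\ref{sub:frame} and~\ref{sub:acp}.

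\begin{theorem}\label{th:frame}
Suppose that a $(K,q,V,\delta)$ approximate Cartesian product exists, and let $z$ be a positive integer with $z/q+q\delta<1$. Then there is a $(K,F,Z,S)$ PDA with
\[
F=zV,\qquad \frac ZF\le\frac zq+q\delta,\qquad \frac SF\le\frac{q-z}{z}.
\]
\hfill$\square$
\end{theorem}

\begin{theorem}\label{th:acp}
For every integer $q\ge2$, every $0<\delta<1$ and every $K\ge K_0(q,\delta)$, there is a $(K,q,V,\delta)$ approximate Cartesian product with $V\le K^{C}$, where $C=O\big((q/\delta)^4\log(q/\delta)\big)$ with an absolute implied constant. \hfill$\square$
\end{theorem}

\subsection{Construction of PDA in Theorem \ref{th:frame}}\label{sub:frame}
Adding one constant to all non-erased entries of column $c$ in both arrays preserves Definition~\ref{def:acp}. By averaging over this constant, we may assume that each column of $\mathbf{A}$ has at most $zV/q$ entries in $[0:z-1]$.

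\begin{construction}\label{con:pda}
Index the rows of $\mathbf{P}$ by $(x,j)\in[1:V]\times[0:z-1]$, and put
\[
\mathbf{P}((x,j),c)=\begin{cases}
(y,a)&\text{if } a=\mathbf{A}(x,c)\in[z:q-1]\text{ and } y=\sigma_{c,\,q+j-a}(x)\text{ is defined},\\
*&\text{otherwise.}
\end{cases}
\]
\hfill$\square$
\end{construction}

\begin{example}
Let both $\mathbf{A}$ and $\mathbf{B}$ list the elements of $\mathbb{Z}_q^K$, and let $\sigma_{c,t}$ add $t$ to coordinate $c$. This is the exact product, with $\delta=0$ and $V=q^K$. For $K=q=2$ and $z=1$, with rows in the order $00,01,10,11$ and the constant $a=1$ omitted, Construction~\ref{con:pda} gives the $(2,4,2,3)$ PDA
\[
\begin{pmatrix} *&*\\ *&00\\ 00&*\\ 01&10\end{pmatrix}.
\]
\hfill$\square$
\end{example}

\begin{proof}[Proof of Theorem \ref{th:frame}]
Suppose that the positions $((x,j),c)$ and $((x',j'),c')$ both hold $(y,a)$. By A1, $\mathbf{B}(y,c)=j$ and $\mathbf{B}(y,c')=j'$. If $c=c'$, then $j=j'$, and $x=x'$ by injectivity. If $c\neq c'$, then A2 gives $\mathbf{A}(x,c')\in\{j',\bot\}$, so $\mathbf{P}((x,j),c')=*$. Symmetrically $\mathbf{P}((x',j'),c)=*$. This proves C3.

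At most $(q-z)V$ symbols occur, and each column has at most $z(zV/q+q\delta V)<F$ stars. Replacing a symbol by a star preserves C3, so we can raise the number of stars in every column to its maximum over the columns. Numbering the remaining symbols then gives C1 and C2.
\end{proof}

\subsection{Construction of the Product in Theorem \ref{th:acp}}\label{sub:acp}
We begin with the idea. In the construction of \cite{FLNRRS,GKK}, the users are nearly orthogonal vectors of length $n=O(\log K)$, and a row is a list of $n$ counters. The entry of a user is obtained by rounding the inner product of its vector with the counters, and user $c$ shifts its entry by adding its own vector. The shift must nearly preserve the uniform distribution on rows. This costs $\Theta(\log n)$ bits per counter and produces the exponent $\log\log K$.

We name the users by bivariate polynomials and move only the counters that lie over a random curve. Their low-order bits can then be shared, and each counter keeps only a constant number of bits of its own. The drawback is that every user who agrees with $c$ on the curve is shifted along with $c$. The entries of these users have to be erased.

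To detect them, we move a second set of counters against $c$ on the curve and towards $c$ on a second curve. A user who agrees with $c$ only on the first curve then sees an unusually large inner product, and is erased. Repeating this passes agreement along a chain of curves, and finally to the whole domain.

The curves in the chain come from larger and larger families. A larger family needs longer counters, but its randomness can hide more moves. We can therefore cut the name of a user into more pieces, and test these from left to right on overlapping counters. When a piece is tested, the pieces to its left are already known to be correct, so their effect on the memory can be reproduced exactly. All later moves disturb the test only slightly. The overlap keeps the total memory at $O(\log K)$ bits.

\begin{remark}
Several ingredients come from other work. The description of the graphs of \cite{FLNRRS,GKK} as relaxed hypercubes is explicit in \cite{AJX}. Codes whose restrictions to many subsets have low degree are the subject of lifting \cite{GKS}, and the low degree of the trace polynomial is also exploited in \cite{GW}. Reusing occupied memory is in the spirit of catalytic computation \cite{BCKLS}. Lemma~\ref{lem:hide} uses the standard second-moment bound for mixtures \cite{IS}, and the final sampling step follows the idea of \cite{New}. \hfill$\square$
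\end{remark}

Throughout the construction, $q$ and $\delta$ are fixed, $K$ is sufficiently large, and $o(1)$ refers to $K\to\infty$.

{\bf Step 1: Parameters.}
Put $\varepsilon=\delta/(50q)<1/100$, $\rho=\lceil64/\varepsilon^2\rceil$, $d=84$ and $\kappa=\log K$. Let $r_0=1$, let $r_1$ be the least power of two with $r_1\ge13q/\varepsilon^2$, and let $r_{k+1}=r_k^6$ for $k\ge1$. Let $L$ be the least index with $r_L\ge2\log\kappa$, and put
\[
r=r_L,\qquad \ell=r^2,\qquad Q=r^{22},\qquad h=\lceil r^{1/12}\rceil,\qquad m=Q^{dh}.
\]
Then $\FF_\ell\subset\FF_Q\subset\FF_m$. We have $2\log\kappa\le r<(2\log\kappa)^6$, so $h=O(\sqrt{\log\kappa})$ and $m=\kappa^{o(1)}$. Finally put
\[
w=\left\lceil\frac{d\kappa}{\varepsilon^2rm\ell\log m}\right\rceil,\qquad n=\rho wrm\ell\log m .
\]
For large $K$,
\begin{equation}\label{eq:n}
\kappa\le n\le 2\rho d\kappa/\varepsilon^2,\qquad r=n^{o(1)},\qquad L\le r .
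\end{equation}

{\bf Step 2: Users and curves.}
Let $\mathcal{P}=\FF_m\times\FF_\ell$. Let $\mathcal{V}$ be the space of polynomials in $\FF_m[X,Y]$ with $\deg_X<\varepsilon m$ and $\deg_Y<\varepsilon\ell/d$. A {\em segment} is a list of $w$ elements of $\mathcal{V}$. Since $\dim\mathcal{V}\ge\varepsilon^2m\ell/d$, there are at least $K$ sequences of $r$ segments. We identify the users with $K$ distinct such sequences.

The {\em curve} of a function $f:\FF_m\to\FF_\ell$ is $\Gamma_f=\{(\alpha,f(\alpha)):\alpha\in\FF_m\}\subset\mathcal{P}$. The next lemma is proved in Appendix~\ref{app:curves}.

\begin{lemma}\label{lem:curves}
A nonzero $P\in\mathcal{V}$ vanishes on at most a $2\varepsilon$ fraction of $\mathcal{P}$. Moreover, there is a family $\mathcal{F}$ of at least $2^{r^7}$ functions $\FF_m\to\FF_\ell$ such that:
\begin{enumerate}
\item for $P\in\mathcal{V}$ and $f\in\mathcal{F}$, $P$ vanishes either on all of $\Gamma_f$ or on at most a $2\varepsilon$ fraction of it;
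\item the vectors $\varphi_f=1_{\Gamma_f}-1/\ell\in\mathbb{R}^{\mathcal{P}}$ satisfy $\|\varphi_f\|^2=m(1-1/\ell)$, and $\langle\varphi_f,\varphi_{f'}\rangle\le(d/Q)\|\varphi_f\|^2$ for $f\ne f'$. \hfill$\square$
\end{enumerate}
\end{lemma}

For each $k\in[1:L]$ fix a subfamily $\mathcal{F}_k\subseteq\mathcal{F}$ with
\begin{equation}\label{eq:Fk}
|\mathcal{F}_k|=2^{20r_k^4\ell}.
\end{equation}
This is possible because $20r^4\ell\le r^7$.

{\bf Step 3: The tree and its words.}
A {\em node} of level $k\in[0:L]$ is a pair $v=(k,j)$ with $j\in[0:r_k-1]$. It {\em owns} the segments with indices in $[jr/r_k+1:(j+1)r/r_k]$. Under inclusion the nodes form a tree with at most $2r$ nodes, whose root has level $0$ and whose leaves have level $L$. A node is {\em to the left of} $v$ if all its segments precede those of $v$.

Put $g_k=\rho w(r/r_k)\log m$. Fix an encoding of the binary strings of length $g_k/\rho$ by vectors in $\{\pm1\}^{g_k}$ such that distinct strings have encodings with inner product at most $\varepsilon g_k$ in absolute value. A random encoding works with positive probability, by Hoeffding's inequality and $2^{2g_k/\rho}e^{-\varepsilon^2g_k/2}<1$.

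Let $c$ be a user and $v$ a node of level $k$. At each point of $\mathcal{P}$, the values of the polynomials of $c$ owned by $v$ form a string of $g_k/\rho$ bits. Encoding all these strings gives a word
\[
u_v(c)\in\{\pm1\}^{\mathcal{P}\times[1:g_k]}\qquad\text{of length } n_k=n/r_k .
\]
We say that the coordinate $(\alpha,\beta,s)$ lies {\em over} the point $(\alpha,\beta)$. We also number the coordinates by $[1:n_k]$, in the same way for all nodes of level $k$. Applying Lemma~\ref{lem:curves} to differences of polynomials gives the following dichotomy.

\begin{itemize}
\item[(D)] Let $\Gamma$ be $\mathcal{P}$ or a curve $\Gamma_f$ with $f\in\mathcal{F}$. For two users $c$ and $c'$, either their polynomials owned by $v$ agree on $\Gamma$, or the average of $u_v(c)_iu_v(c')_i$ over the coordinates $i$ lying over $\Gamma$ is at most $3\varepsilon$ in absolute value. Polynomials of $\mathcal{V}$ that agree on $\mathcal{P}$ are equal.
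\end{itemize}

{\bf Step 4: The memory.}
The memory consists of {\em cells}, each holding $+1$ or $-1$. Put
\[
D_k=3\log r_{k+1}\quad(k<L),\qquad D_L=r,\qquad o_k=\sum_{k'<k}D_{k'}n_{k'} .
\]
There are two tapes, each of $5n+o_{L+1}$ cells. The even levels use one tape and the odd levels use the other. For each coordinate $i\in[1:n_k]$, the node $(k,j)$ has a {\em register}, which is the list of cells
\[
o_k+(5j+e-1)n_k+i,\qquad e=1,\ldots,D_k,
\]
of its tape. The cell with $e=1$ is the {\em leading cell}. The registers of a node are disjoint. Their union is an interval, called the {\em window} of the node. Windows of different nodes may overlap, subject to the following two facts.

\begin{itemize}
\item[(W1)] The window of $v=(k,j)$ is disjoint from the window of every node $(k',j')$ that has $k'>k$ and is not to the left of $v$. Indeed, such a node has $j'n_{k'}\ge jn_k$ and $o_{k'}\ge o_k+D_kn_k$. In particular, the window of the root meets no other window.
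\item[(W2)] Let $a\ge1$. If $5a\ge D_k$, the windows of $(k,j)$ and $(k,j+a)$ are disjoint. Otherwise, for each $i$, the first $D_k-5a$ cells of register $i$ of $(k,j+a)$ are the last $D_k-5a$ cells of register $i$ of $(k,j)$, and the windows share no other cells. In particular, all registers of one level have distinct leading cells.
\end{itemize}

Each node of level $k<L$ also has private {\em scratch registers}, off the tapes. There is one for each $(\alpha,s)\in\FF_m\times[1:g_k]$, and it has $r$ cells. The {\em extended register} of the coordinate $(\alpha,\beta,s)$ is its register followed by the scratch register $(\alpha,s)$. Thus the coordinates over one curve have disjoint extended registers. At a leaf, the extended register is just the register.

We have $\sum_{k=1}^{L-1}D_k/r_k\le\sum_{k\ge1}18(\log r_k)/r_k\le1$, so $o_{L+1}\le(D_0+2)n$. The number of scratch cells is $Lnr/\ell\le n$. Hence the set $\mathcal{X}$ of all memory states satisfies
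\begin{equation}\label{eq:size}
\kappa\le\log|\mathcal{X}|\le(2D_0+15)n .
\end{equation}

{\bf Step 5: The moves.}
The {\em value} of a list of cells is $\val(x_1,\ldots,x_D)=\sum_e2^{1-e}x_e\in(-2,2)$. The $2^D$ possible values are equally spaced at distance $2^{2-D}$, and their order is the lexicographic order. The basic operation is given by the next lemma, proved in Appendix~\ref{app:push}.

\begin{lemma}\label{lem:push}
Let $x\in\{\pm1\}^D$ have independent entries with means $b_1,\ldots,b_D$, and let $\eta$ be a real number with $|\eta|+\sum_e|b_e|\le1/2$. There is a rule, depending only on $\eta$ and the means, that turns $x$ and an independent uniform seed in $[0,1]$ into $x'\in\{\pm1\}^D$ such that:
\begin{enumerate}
\item the entries of $x'$ are independent, with means $b_1+\eta,b_2,\ldots,b_D$;
\item the change in the value of any nonempty prefix is zero or has the sign of $\eta$, and its mean is $\eta$;
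\item $|\val(x')-\val(x)|\le4|\eta|+2^{2-D}$.
\end{enumerate}
We call this operation a {\em push by} $\eta$. \hfill$\square$
\end{lemma}

Put $\lambda_0=\varepsilon/q$ and $\lambda_k=r_k$ for $k\ge1$, and let
\[
\Delta_k=\lambda_k\sqrt n,\qquad \eta_k=\frac{\ell\Delta_k}{n_k}=\frac{\ell\lambda_kr_k}{\sqrt n}.
\]
A {\em sample} $\omega$ consists of the following independent uniform choices: an initial state $\mathbf{x}(\omega)\in\mathcal{X}$, functions $f_k\in\mathcal{F}_k$ for $k\in[1:L]$, and two seeds for every coordinate of every node, one for each of the two steps below.

\begin{construction}\label{con:run}
Let $c$ be a user and $t\in[1:q-1]$. The {\em run of $(c,t)$} on $\omega$ starts from the state $\mathbf{x}(\omega)$. It keeps a real vector $\mathbf{b}$ indexed by the cells, initially zero. Each push uses the current entries of $\mathbf{b}$ as the means, and then adds its amount to the entry of the leading cell.

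The run visits the nodes in post-order: first the subtrees of the children of a node, from left to right, and then the node itself. At a node $v$ of level $k$, with $u=u_v(c)$, it performs two steps.
\begin{itemize}
\item {\em Up step.} If $k<L$, let $I_v$ be the set of coordinates over $\Gamma_{f_{k+1}}$. If $k=L$, let $I_v$ be the set of all coordinates. For each $i\in I_v$, push the extended register of $i$ by
\[
t\eta_0u_i\quad\text{if }k=0,\qquad \eta_ku_i\quad\text{if }0<k<L,\qquad \eta_Lu_i/\ell\quad\text{if }k=L .
\]
\item {\em Down step}, omitted at the root. For each coordinate $i$ over $\Gamma_{f_k}$, push the leading cell of register $i$, regarded as a list of length one, by $-\eta_ku_i$.
\end{itemize}
The final state is denoted by $\mathbf{y}_{c,t}(\omega)$. \hfill$\square$
\end{construction}

The vector $\mathbf{b}$ depends only on $c$, $t$ and $f_1,\ldots,f_L$. Every amount is at most $r^4/\sqrt n$ in absolute value, an entry of $\mathbf{b}$ receives at most $2(L+1)$ amounts, and an extended register has at most $2r$ cells. So the size condition of Lemma~\ref{lem:push} always holds. By induction on the steps we obtain the following invariant.

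\begin{itemize}
\item[(I)] Conditionally on $f_1,\ldots,f_L$, the cells are independent with mean vector $\mathbf{b}$ after every step. The pushes within one step are conditionally independent, since they act on disjoint cells with separate seeds.
\end{itemize}

In an up step, each amount $\eta$ satisfies $|\eta|\ge1/\sqrt n\ge\kappa^{-2}\ge2^{-r}$, and each extended register has at least $r$ cells. Such a push therefore changes the value by at most $8|\eta|$.

{\bf Step 6: The tests.}
For a state $\mathbf{x}$, a user $c$ and a node $v$ of level $k$, define
\begin{align*}
\Phi_v^c(\mathbf{x})&=\sum_{i}u_v(c)_i\,\val(\text{register $i$ of $v$}),\\
\Psi_{v,f}^c(\mathbf{x})&=2^{-D_k}\sum_{i\text{ over }\Gamma_f}u_v(c)_i\,\val(\text{scratch register of $i$ at $v$})\qquad(k<L,\ f\in\mathcal{F}_{k+1}).
\end{align*}
Call $\mathbf{x}$ {\em $(v,c)$-typical} if both of the following hold:
\begin{itemize}
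\item when $k\ge1$, $|\Phi_v^c(\mathbf{x})|\le\varepsilon\Delta_k$;
\item when $k<L$, $|\Psi_{v,f}^c(\mathbf{x})|\le\varepsilon\Delta_k$ for every $f\in\mathcal{F}_{k+1}$.
\end{itemize}
Let $\mathcal{Y}_c$ be the set of states that are $(v,c)$-typical for all $v$. Let $\Omega_c$ be the set of samples $\omega$ such that, for every $v$, the run of $(c,t)$ on $\omega$ is in a $(v,c)$-typical state just before it visits $v$. The root is visited last, so $\Omega_c$ does not depend on $t$. The {\em height} of $c$ in the state $\mathbf{x}$ is
\[
H_c(\mathbf{x})=\Phi^c_{\rm root}(\mathbf{x})/\Delta_0 .
\]

The following three lemmas are proved in Appendices~\ref{app:hide}, \ref{app:typ} and~\ref{app:sound}. In each of them $(c,t)$ is fixed and $\omega$ is random.

\begin{lemma}\label{lem:hide}
The distribution of $\mathbf{y}_{c,t}(\omega)$ is within distance $\varepsilon$ of uniform. For every node $v$, the distribution of the state just before the visit of $v$ is within distance $O(r^{-2})$ of uniform, with an absolute implied constant. \hfill$\square$
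\end{lemma}

\begin{lemma}\label{lem:typ}
Each of the events $\omega\in\Omega_c$ and $\mathbf{y}_{c,t}(\omega)\in\mathcal{Y}_c$ has probability at least $1-2\varepsilon$. \hfill$\square$
\end{lemma}

\begin{lemma}\label{lem:sound}
With probability at least $1-\varepsilon$, the following holds simultaneously for all users $c'$. If $\omega\in\Omega_{c'}$ and $\mathbf{y}_{c,t}(\omega)\in\mathcal{Y}_{c'}$, then
\[
H_{c'}(\mathbf{y}_{c,t}(\omega))-H_{c'}(\mathbf{x}(\omega))=\begin{cases}t\pm4q\varepsilon&\text{if }c'=c,\\ 0\pm4q\varepsilon&\text{if }c'\ne c.\end{cases}
\]
\hfill$\square$
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:acp}]
By averaging, each user $c$ has an offset $s_c\in[0,1)$ such that $H_c(\mathbf{x}(\omega))+s_c$ is within $4q\varepsilon$ of an integer with probability at most $8q\varepsilon$. Put $a_c(\omega)=\bot$ if this happens or if $\omega\notin\Omega_c$. Put $a'_c(\mathbf{y})=\bot$ if $\mathbf{y}\notin\mathcal{Y}_c$. In all other cases put
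\[
a_c(\omega)=\lfloor H_c(\mathbf{x}(\omega))+s_c\rfloor\bmod q,\qquad a'_c(\mathbf{y})=\lfloor H_c(\mathbf{y})+s_c\rfloor\bmod q .
\]
Call $\omega$ {\em good} for $(c,t)$ if the conclusion of Lemma~\ref{lem:sound} holds and neither $a_c(\omega)$ nor $a'_c(\mathbf{y}_{c,t}(\omega))$ is $\bot$. By Lemmas~\ref{lem:typ} and~\ref{lem:sound}, this has probability at least $1-(5+8q)\varepsilon$. If $\omega$ is good and $\mathbf{y}=\mathbf{y}_{c,t}(\omega)$, then
\begin{equation}\label{eq:labels}
a'_c(\mathbf{y})=a_c(\omega)+t,\qquad a'_{c'}(\mathbf{y})=a_{c'}(\omega)\ \text{ for each $c'\ne c$ for which neither is $\bot$}.
\end{equation}

Let $V=|\mathcal{X}|^2$, and draw independent samples $\omega_1,\ldots,\omega_V$. For each $(c,t)$, consider the event of being good, and the $2^{|\mathcal{X}|}$ events that $\mathbf{y}_{c,t}$ lies in a given subset of $\mathcal{X}$. By Hoeffding's inequality, the probability that any of these events has an empirical frequency more than $\varepsilon$ away from its probability is at most
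\[
2qK(2^{|\mathcal{X}|}+1)\exp(-2\varepsilon^2|\mathcal{X}|^2)<1 ,
\]
where we used $K\le|\mathcal{X}|$. Fix samples for which no such deviation occurs. Then, for each $(c,t)$, at most $(6+8q)\varepsilon V$ samples are not good. By Lemma~\ref{lem:hide}, the empirical distribution of $\mathbf{y}_{c,t}$ is within distance $2\varepsilon$ of uniform.

Let $\mathbf{A}(x,c)=a_c(\omega_x)$. Index the rows of $\mathbf{B}$ by $(\mathbf{y},i)\in\mathcal{X}\times[1:|\mathcal{X}|]$, and let $\mathbf{B}((\mathbf{y},i),c)=a'_c(\mathbf{y})$. To define $\sigma_{c,t}$, take for each $\mathbf{y}$ the indices $x$ for which $\omega_x$ is good and $\mathbf{y}_{c,t}(\omega_x)=\mathbf{y}$. Map as many of them as possible to distinct rows $(\mathbf{y},i)$. The number of good indices left over is at most
\[
\sum_{\mathbf{y}}\max\big\{0,\ |\{x:\mathbf{y}_{c,t}(\omega_x)=\mathbf{y}\}|-|\mathcal{X}|\big\}\le2\varepsilon V .
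\]
Thus $\sigma_{c,t}$ is undefined on at most $(8+8q)\varepsilon V\le\delta V$ rows, and \eqref{eq:labels} gives A1 and A2. Finally, \eqref{eq:n} and \eqref{eq:size} give
\[
\log V\le 4(2D_0+15)\rho d\,\varepsilon^{-2}\log K .
\]
Since $\rho=O(\varepsilon^{-2})$ and $D_0=O(\log(q/\varepsilon))$, the exponent is as stated.
\end{proof}

\section{Applications of the Framework}\label{sec:app}
\subsection{Coded Caching with Polynomial Subpacketization}
We take \eqref{eq:MN} as the definition of $R_{MN}$, whether or not $K\mu$ is an integer.

\begin{theorem}\label{th:main}
For every $0<\mu<1$ and $0<\varepsilon<1$ there is a constant $C$ such that, for all sufficiently large $K$, there is a $(K,F,Z,S)$ PDA with
\[
\frac ZF\le\mu,\qquad \frac SF\le(1+\varepsilon)R_{MN},\qquad F\le K^C .
\]
Hence every $(K,M,N)$ caching system with $M/N=\mu$ and $K$ large has a scheme with load at most $(1+\varepsilon)R_{MN}$ and subpacketization at most $K^C$. For fixed $\mu$, the exponent $C$ is bounded by a polynomial in $1/\varepsilon$. \hfill$\square$
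\end{theorem}

\begin{proof}
For an integer $q$, put $z=\lfloor\mu q\rfloor-1$ and $\delta=q^{-2}$. Then $z/q+q\delta\le\mu$ and $z/q\ge\mu-2/q$. So we can choose $q=O_\mu(1/\varepsilon)$ such that $z\ge1$ and $(q-z)/z\le(1+\varepsilon/2)(1-\mu)/\mu$. For large $K$ the last quantity is at most $(1+\varepsilon)R_{MN}$, and $z\le K$. Now apply Theorem~\ref{th:acp}, Theorem~\ref{th:frame} and Lemma~\ref{lem:pda}.
\end{proof}

Letting $\varepsilon$ decrease sufficiently slowly with $K$ gives schemes that are asymptotically optimal in the sense of \cite{WCWC}.

\begin{corollary}
Let $0<\mu<1$, and let $C(K)$ be any function tending to infinity. There are PDA schemes with memory ratio at most $\mu$, load at most $(1+o(1))R_{MN}$ and subpacketization at most $K^{C(K)}$ for all large $K$. \hfill$\square$
\end{corollary}

\subsection{Ruzsa--Szemer\'edi Graphs}
In this subsection $n$ denotes the number of vertices of a graph.

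\begin{theorem}\label{th:rs}
For every $0<\gamma<1/4$ there is $\beta>0$ such that, for all sufficiently large $n$, the edges of some bipartite graph on $n$ vertices can be partitioned into at least $n^\beta$ induced matchings of size $\lceil\gamma n\rceil$. \hfill$\square$
\end{theorem}

\begin{proof}
Choose $\delta>0$ with $(1-\delta)/4>\gamma$, and let $C$ be the exponent of Theorem~\ref{th:acp} for $q=2$. Take a $(K,2,V,\delta)$ approximate Cartesian product with $K=\lceil n^{1/(3C)}\rceil$, so that $V\le\sqrt n$. After adding a constant to each column, we may assume that each set
\[
E_c=\{(x,\sigma_{c,1}(x)):\ \sigma_{c,1}(x)\text{ is defined and }\mathbf{A}(x,c)=1\}
\]
has at least $(1-\delta)V/2$ elements. It is a matching between the rows of $\mathbf{A}$ and the rows of $\mathbf{B}$.

If $x$ and $y$ are both covered by $E_{c'}$, then $\mathbf{A}(x,c')=1$ and $\mathbf{B}(y,c')=0$. By A2, the pair $(x,y)$ then belongs to no $E_c$ with $c\ne c'$. So the matchings are edge-disjoint and induced in their union. Take $\lfloor n/(2V)\rfloor$ disjoint copies of this graph, and add isolated vertices to reach $n$ vertices. The copies of $E_c$ form an induced matching with at least $(1-\delta-o(1))n/4$ edges. Deleting the surplus edges completes the proof.
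\end{proof}

At $\gamma=1/4$ there can be only $O(\log n)$ matchings \cite{FHS}, so the range of $\gamma$ cannot be enlarged. The existence of $n^{\Omega(1)}$ induced matchings of linear size has served as a hypothesis for streaming lower bounds, in particular for the multi-pass lower bound on estimating the size of a maximum matching in \cite{AS}; see the discussion in \cite{LNNS}. Theorem~\ref{th:rs} proves this hypothesis.

\subsection{Performance Analysis}
\begin{itemize}
\item {\it Comparison with Scheme C in \cite{WCWC}.} That scheme has load $(q-z)/z$ at memory ratio $z/q$, with $F=z{q\choose z}^{K/q}$. Theorems~\ref{th:frame} and~\ref{th:acp} reach the same load with polynomial $F$, once the memory ratio is raised by an arbitrarily small constant.
\item {\it Comparison with \cite{STD} and \cite{FLNRRS,GKK}.} The scheme of \cite{STD} has a smaller subpacketization than ours, but its load is unbounded. The graphs of \cite{FLNRRS,GKK} give a bounded load, with an exponent of order $\log\log K$ where ours is constant.
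\item {\it Comparison with the converse bounds.} For $N\ge K$, every scheme with uncoded placement has load at least $R_{MN}$, whatever its subpacketization \cite{WTP,YMA}. Thus restricting to polynomial subpacketization costs an arbitrarily small factor in load. By \cite{SZG}, ``polynomial'' cannot be replaced by ``linear'' for PDAs.
\end{itemize}
These comparisons are asymptotic. Our proof is probabilistic, and both the exponent and the threshold on $K$ are very large. It does not improve on the known schemes at practical numbers of users.

\section{Conclusion}\label{sec:con}
We showed that a $K$-fold Cartesian product can be imitated with polynomially many rows if a small fraction of the entries may be erased. This gives PDAs with polynomial subpacketization whose load is within any fixed factor $1+\varepsilon$ of the MN load, at every memory ratio. It also gives RS graphs with polynomially many induced matchings of linear size. We do not know whether the exponent can be made independent of $\varepsilon$, or how close to $1$ it can be for a bounded load. Finding an explicit construction with a small exponent is also open.

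\appendices

\section{Proof of Lemma \ref{lem:curves}}\label{app:curves}
\begin{proof}
Let $P\in\mathcal{V}$ be nonzero. For all but at most $\varepsilon m$ values of $\alpha$, the polynomial $P(\alpha,Y)$ is nonzero, and then it has at most $\varepsilon\ell$ roots. This proves the first assertion.

Identify $\FF_m$ with $(\FF_Q^h)^d$ as a vector space over $\FF_Q$, and write $\alpha=(\alpha_1,\ldots,\alpha_d)$. For each $d$-linear form $T$ on $\FF_Q^h$, put
\[
f_T(\alpha)=\Tr_{Q/\ell}\,T(\alpha_1,\ldots,\alpha_d).
\]
Let $\mathcal{F}$ consist of these functions. The number of forms is $Q^{h^d}\ge2^{r^7}$.

1) The function $f_T$ is $d$-linear over $\FF_\ell$, so it is a polynomial of degree at most $d$ in the $\FF_\ell$-coordinates of $\alpha$. Each coordinate is an $\FF_\ell$-linear map $\FF_m\to\FF_\ell$. It therefore equals $\Tr_{m/\ell}(a\alpha)$ for some $a\in\FF_m$, which is a polynomial in $\alpha$ of degree at most $m/\ell$. Hence $f_T$ is represented by a polynomial in $\FF_m[X]$ of degree at most $dm/\ell$. For $P\in\mathcal{V}$, the polynomial $P(X,f_T(X))$ has degree less than $\varepsilon m+(\varepsilon\ell/d)(dm/\ell)=2\varepsilon m$. So it is zero or has at most $2\varepsilon m$ roots.

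2) Let $T\ne T'$, and let $\alpha$ be uniform. Substituting a uniform vector for one argument of a nonzero multilinear form gives the zero form with probability at most $1/Q$. So, except with probability at most $d/Q$, the linear form $(T-T')(\alpha_1,\ldots,\alpha_{d-1},\cdot)$ is nonzero. In that case $f_T(\alpha)-f_{T'}(\alpha)$ is uniform on $\FF_\ell$. Therefore
\[
|\Gamma_{f_T}\cap\Gamma_{f_{T'}}|\le\frac m\ell+\frac dQ\,m\Big(1-\frac1\ell\Big).
\]
In particular, distinct forms give distinct functions. Both claims now follow from the identity $\langle\varphi_f,\varphi_{f'}\rangle=|\Gamma_f\cap\Gamma_{f'}|-m/\ell$.
\end{proof}

\section{Proof of Lemma \ref{lem:push}}\label{app:push}
\begin{proof}
By negating all signs if necessary, assume $\eta\ge0$. Let $G$ and $G'$ be the distribution functions of the value under the old and the new product distribution. The new distribution is obtained by moving mass $\eta/2$ from the lists with $x_1=-1$ to those with $x_1=1$, so
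\[
G-\eta/2\le G'\le G .
\]
Every list has new probability at least $2^{-D}(1-\eta-\sum_e|b_e|)\ge2^{-D-1}$.

We use the quantile coupling. Let $a=\val(x)$, and use the seed to choose $U$ uniformly in $(G(a^-),G(a)]$. Then $U$ is uniform on $(0,1]$. Let $x'$ be the list with the least value $a'$ such that $G'(a')\ge U$. This gives 1).

Since $G'\le G$, we have $a'\ge a$. The value of a prefix is a nondecreasing function of the value of the list, and by 1) its mean increases by $\eta$. This gives 2).

Suppose that $a'>a$, with $s$ possible values strictly between them. Then
\[
s2^{-D-1}\le G'(a'^-)-G'(a)\le U-G(a)+\eta/2\le\eta/2 .
\]
Hence $a'-a=(s+1)2^{2-D}\le4\eta+2^{2-D}$, which is 3).
\end{proof}

\section{Proof of Lemma \ref{lem:hide}}\label{app:hide}
\begin{proof}
Stop the run after any fixed number of complete visits. We first write the mean vector $\mathbf{b}$ as a sum of independent terms.

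For each level $k$, define a linear map $U_k$ from $\mathbb{R}^{\mathcal{P}}$ to vectors indexed by the cells. If $v$ is a visited node of level $k$ and $i$ is a coordinate over the point $p$, then $U_k\varphi$ has the entry $u_v(c)_i\varphi(p)$ at the leading cell of register $i$ of $v$. Its other entries are zero. By (W2) these cells are distinct, so $\|U_k\|^2\le r_kg_k=n/(m\ell)$. Put $T_0=t\eta_0U_0$, and $T_k=\eta_kU_k$ for $k\ge1$. Then
\begin{equation}\label{eq:T}
\sqrt m\,\|T_k\|\le r_k^2\sqrt\ell\qquad(0\le k\le L).
\end{equation}
The contributions to $\mathbf{b}$ of level $0$, of a level $0<k<L$, and of level $L$ are respectively
\[
T_01_{\Gamma_{f_1}},\qquad T_k\big(1_{\Gamma_{f_{k+1}}}-1_{\Gamma_{f_k}}\big),\qquad T_L\big(1_{\mathcal{P}}/\ell-1_{\Gamma_{f_L}}\big).
\]
Thus $\mathbf{b}=\sum_{k=0}^L\mathbf{b}_k$, where
\[
\mathbf{b}_0=T_01_{\mathcal{P}}/\ell,\qquad \mathbf{b}_k=(T_{k-1}-T_k)\varphi_{f_k}\quad(k\ge1).
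\]
The vector $\mathbf{b}_0$ is not random. It is zero before the root is visited, and afterwards it has norm $t\lambda_0\le\varepsilon$. Put $B_0=1$, and $B_k=2r_k^2\sqrt\ell$ for $k\ge1$. By \eqref{eq:T} we have $\|\mathbf{b}_k\|\le B_k$. Also $B_0+\cdots+B_k\le3r_k^2\sqrt\ell$.

By (I), the density of the state with respect to the uniform distribution is $\EE\prod_e(1+\mathbf{b}(e)x_e)$, where $e$ ranges over the cells. Let $\tilde{\mathbf{b}}=\sum_k\tilde{\mathbf{b}}_k$ be an independent copy of $\mathbf{b}$. The $\chi^2$-divergence from the uniform distribution satisfies
\begin{equation}\label{eq:chi}
1+\chi^2=\EE\prod_e\big(1+\mathbf{b}(e)\tilde{\mathbf{b}}(e)\big)\le\EE\exp\langle\mathbf{b},\tilde{\mathbf{b}}\rangle .
\end{equation}

Put $\theta=r^{-10}$, so that $d/Q\le\theta^2/2$. For any fixed $\psi\in\mathbb{R}^{\mathcal{P}}$, at most $2/\theta^2$ functions $f\in\mathcal{F}$ satisfy
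\begin{equation}\label{eq:few}
\langle\varphi_f,\psi\rangle>\theta\|\varphi_f\|\|\psi\| .
\end{equation}
Indeed, if $s$ functions do, then the sum of their unit vectors $\varphi_f/\|\varphi_f\|$ has norm at least $s\theta$. By Lemma~\ref{lem:curves}, its squared norm is at most $s+s^2\theta^2/2$. So $s\le2/\theta^2$.

Call a pair $(k,k')\ne(0,0)$ {\em bad} if $\langle\mathbf{b}_k,\tilde{\mathbf{b}}_{k'}\rangle>\theta B_kB_{k'}$. Suppose that $k\ge k'$, and condition on $\tilde{\mathbf{b}}_{k'}$. Let $\psi=(T_{k-1}-T_k)^{\top}\tilde{\mathbf{b}}_{k'}$. Then $\|\varphi_{f_k}\|\|\psi\|\le B_kB_{k'}$, so the pair can be bad only if $f_k$ satisfies \eqref{eq:few}. By this and the symmetric argument, each pair is bad with probability at most $2r^{20}/|\mathcal{F}_{\max(k,k')}|$.

The pairs other than $(0,0)$ that are not bad contribute at most $\theta(3r^2\sqrt\ell)^2=9r^{-4}$ to $\langle\mathbf{b},\tilde{\mathbf{b}}\rangle$. So if no pair is bad, then $\langle\mathbf{b},\tilde{\mathbf{b}}\rangle\le\|\mathbf{b}_0\|^2+9r^{-4}$. If $k$ is the largest index occurring in a bad pair, then $\langle\mathbf{b},\tilde{\mathbf{b}}\rangle\le9r_k^4\ell+1$. By \eqref{eq:Fk} and \eqref{eq:chi},
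\[
1+\chi^2\le e^{\|\mathbf{b}_0\|^2+9r^{-4}}+\sum_{k=1}^L(2k+1)\,2r^{20}\,2^{-20r_k^4\ell}e^{9r_k^4\ell+1}
\le e^{\|\mathbf{b}_0\|^2}+O(r^{-4}),
\]
where we used $e^9<2^{13}$, $\ell=r^2$ and $L\le r$. The distance from uniform is at most $\frac12\sqrt{\chi^2}$. This is $O(r^{-2})$ when $\mathbf{b}_0=0$, and at most $\varepsilon$ when $\|\mathbf{b}_0\|\le\varepsilon$.
\end{proof}

\section{Proof of Lemma \ref{lem:typ}}\label{app:typ}
\begin{proof}
First let $\mathbf{x}$ be a uniform state. At a node of level $k\ge1$, the sum $\Phi_v^c(\mathbf{x})$ has mean zero and variance at most $2n_k$. By Chebyshev's inequality, it exceeds $\varepsilon\Delta_k$ in absolute value with probability at most $2/(\varepsilon^2r_k^3)$. The sum of these bounds over all nodes is at most $4/(\varepsilon r_1)^2\le\varepsilon/2$.

At a node of level $k<L$, the sum $\Psi_{v,f}^c(\mathbf{x})$ has at most $n/\ell$ independent terms of mean zero, each at most $2^{1-D_k}$ in absolute value. By Hoeffding's inequality,
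\[
\Pr\big(|\Psi_{v,f}^c(\mathbf{x})|>\varepsilon\Delta_k\big)\le2\exp\big(-\varepsilon^2\lambda_k^2r_{k+1}^6\ell/8\big)\le2\exp\big(-20r_{k+1}^4\ell\big),
\]
because $\varepsilon\lambda_kr_{k+1}\ge\varepsilon\lambda_0r_1\ge13$. By \eqref{eq:Fk}, the sum of these bounds over all nodes and all $f\in\mathcal{F}_{k+1}$ is at most $4r(2/e)^{\ell}=o(1)$. Therefore
\[
\sum_v\Pr\big(\mathbf{x}\text{ is not $(v,c)$-typical}\big)\le\varepsilon .
\]
Lemma~\ref{lem:hide} now gives $\Pr(\mathbf{y}_{c,t}(\omega)\notin\mathcal{Y}_c)\le2\varepsilon$ and $\Pr(\omega\notin\Omega_c)\le\varepsilon+2r\cdot O(r^{-2})\le2\varepsilon$.
\end{proof}

\section{Proof of Lemma \ref{lem:sound}}\label{app:sound}
Fix $(c,t)$. For a node $v$ of level $k$ and a user $c'$, put
\[
\gamma_v(c')=\frac1{|I_v|}\sum_{i\in I_v}u_v(c)_iu_v(c')_i,\qquad
\Theta_v^{c'}=\begin{cases}\Phi_v^{c'}+\Psi_{v,f_{k+1}}^{c'}&\text{if }k<L,\\ \Phi_v^{c'}&\text{if }k=L.\end{cases}
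\]
Let $t_v=t$ at the root, and $t_v=1$ at all other nodes. Call the run of $(c,t)$ {\em regular} if every node $v$, with $k$ denoting its level, satisfies the following conditions.
\begin{enumerate}
\item[{\bf R1:}] For every user $c'$, the up step at $v$ changes $\Theta_v^{c'}$ by $t_v\Delta_k(\gamma_v(c')\pm\varepsilon)$.
\item[{\bf R2:}] If $k\ge1$, the down step at $v$ changes $\Phi_v^c$ by $-\Delta_k(1\pm\varepsilon)$.
\item[{\bf R3:}] If $k\ge1$, the absolute changes in the values of the registers of $v$, summed over these registers and over all steps after the visit of $v$, total at most $\Delta_k/4$.
\end{enumerate}

\begin{lemma}\label{lem:reg}
The run is regular with probability at least $1-\varepsilon$. \hfill$\square$
\end{lemma}

\begin{proof}
Condition on $f_1,\ldots,f_L$, so that (I) applies.

{\it R1.} Put $s=|I_v|\ge n/r^3$. In all three cases of the up step, coordinate $i$ is pushed by $\eta u_v(c)_i$ with $\eta=t_v\Delta_k/s$. Let $\xi_i$ be the resulting change in the value of its extended register. This value is the value of the register plus, when $k<L$, $2^{-D_k}$ times the value of the scratch register. So $\Theta_v^{c'}$ changes by $\sum_{i\in I_v}u_v(c')_i\xi_i$.

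The terms of this sum are independent, each lies in an interval of length $8\eta$, and the sum has mean $\eta s\gamma_v(c')$. By Hoeffding's inequality, R1 fails for a given $c'$ with probability at most $2\exp(-\varepsilon^2s/32)$. This event depends on $c'$ only through the restriction of $u_v(c')$ to $I_v$. Each block of $g_k$ coordinates encodes $g_k/\rho$ bits, so there are at most $2^{s/\rho}\le\exp(\varepsilon^2s/64)$ such restrictions. A union bound over them and over the nodes shows that R1 fails with probability $o(1)$.

{\it R2.} The decrease of $\Phi_v^c$ is a sum of $n_k/\ell$ independent variables in $\{0,2\}$, each of mean $\eta_k$. It has mean $\Delta_k\ge\sqrt n$ and variance at most $2\Delta_k$. By Chebyshev's inequality, R2 fails at some node with probability at most $4r/(\varepsilon^2\sqrt n)=o(1)$.

{\it R3.} Let $v=(k,j)$ with $k\ge1$. No node visited after $v$ is to the left of $v$. By (W1), neither the later nodes of larger level nor the root can touch the window of $v$. Level $k-1$ uses the other tape. It remains to consider the nodes $(k,j+a)$ with $a\ge1$, and the nodes with levels in $[1:k-2]$.

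Consider one of the two steps at $(k,j+a)$, where $5a<D_k$. By (W2), a push at coordinate $i$ changes the value of register $i$ of $v$ by $2^{-5a}$ times the change in a prefix of the pushed list. By Lemma~\ref{lem:push}, the latter change has a fixed sign, so its expected absolute value equals the absolute value of the amount. These absolute amounts sum to $\Delta_k$ in either step.

The total absolute change caused by this step is therefore a sum of independent variables in $[0,4]$, with mean $2^{-5a}\Delta_k$ and variance at most $4\Delta_k$. It exceeds its mean by more than $\Delta_k/r^2$ with probability at most $4r^4/\sqrt n$. There are $O(r^2)$ choices of $v$, $a$ and the step. So with probability $1-o(1)$, for every $v$, the nodes of its own level contribute at most
\[
2\Delta_k\sum_{a\ge1}2^{-5a}+\frac{2\Delta_k}{r}\le\frac{\Delta_k}8 .
\]

Now let $k'\in[1:L-2]$, and let $J_{k'}$ be the number of changes of tape cells made by all nodes of level $k'$. These nodes make $n/\ell$ up pushes and $n/\ell$ down pushes, and $\eta_{k'}n/\ell=r_{k'}^2\sqrt n$. A register that changes does so by at least $2^{2-D_{k'}}$ in value. Hence an up push changes its register with probability at most $\eta_{k'}2^{D_{k'}-2}$, and then it alters at most $D_{k'}$ tape cells. A down push alters one cell with probability $\eta_{k'}/2$. Thus
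\[
\EE J_{k'}\le r_{k'}^2D_{k'}2^{D_{k'}}\sqrt n\le r_{k'+1}^4\sqrt n ,
\]
since $2^{D_{k'}}=r_{k'+1}^3$ and $r_{k'}^2D_{k'}=18r_{k'}^2\log r_{k'}\le r_{k'+1}$. By Markov's inequality, $J_{k'}\le r_{k'+1}^5\sqrt n$ for all these $k'$, except with probability at most $\sum_{k'\ge1}1/r_{k'+1}\le\varepsilon/2$.

A change of one cell affects at most one register of $v$, and changes its value by at most $2$. So for $k\ge3$ the levels in $[1:k-2]$ contribute at most
\[
2\sum_{k'=1}^{k-2}r_{k'+1}^5\sqrt n\le4r_{k-1}^5\sqrt n=\frac{4\Delta_k}{r_{k-1}}\le\frac{\Delta_k}8 .
\]
For $k\le2$ there are no such levels. This proves R3. The total failure probability is at most $\varepsilon/2+o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sound}]
Assume that the run of $(c,t)$ on $\omega$ is regular, and write $\mathbf{y}=\mathbf{y}_{c,t}(\omega)$. Let $c'$ be any user with $\omega\in\Omega_{c'}$ and $\mathbf{y}\in\mathcal{Y}_{c'}$. The rest of the argument is deterministic.

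{\it Claim.} Let $v$ be a node of level $k\ge1$. Suppose that
\begin{enumerate}
\item[(a)] the segments of $c$ and $c'$ that precede those of $v$ are equal, and
\item[(b)] the polynomials of $c$ and $c'$ owned by $v$ agree on $\Gamma_{f_k}$.
\end{enumerate}
Then the segments of $c$ and $c'$ owned by $v$ are equal.

To prove the Claim, compare the runs of $(c,t)$ and $(c',t)$ on the same sample $\omega$. Before visiting $v$, a run visits first all nodes to the left of $v$ and then the descendants of $v$. By (a), the two runs coincide as long as they visit nodes to the left of $v$. By (W1), the descendants of $v$ do not touch its window, and its scratch registers are private. So just before the visit of $v$, the two runs have the same contents in the window and the scratch registers of $v$.

Since $\omega\in\Omega_{c'}$, it follows that the run of $(c,t)$ is in a $(v,c')$-typical state at that moment. The final state $\mathbf{y}$ is also $(v,c')$-typical. Thus $|\Theta_v^{c'}|\le2\varepsilon\Delta_k$ at both times.

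Between these two times, $\Theta_v^{c'}$ changes as follows. The up step adds $\Delta_k(\gamma_v(c')\pm\varepsilon)$, by R1. By (b), the words $u_v(c)$ and $u_v(c')$ coincide over $\Gamma_{f_k}$, so the down step adds $-\Delta_k(1\pm\varepsilon)$, by R2. All later steps together change it by at most $\Delta_k/4$, by R3. Hence
\[
|\gamma_v(c')-1|\le6\varepsilon+\tfrac14 ,
\]
and in particular $\gamma_v(c')>3\varepsilon$.

We now use induction on $L-k$. If $k=L$, then (D) with $\Gamma=\mathcal{P}$ shows that the segments owned by $v$ are equal. If $k<L$, then (D) shows that the polynomials owned by $v$ agree on $\Gamma_{f_{k+1}}$, so every child of $v$ satisfies (b). The first child satisfies (a). Applying the Claim to the children from left to right establishes (a) for each next child, and shows that all their segments are equal. This proves the Claim.

If all polynomials of $c$ and $c'$ agree on $\Gamma_{f_1}$, then the Claim, applied from left to right to the children of the root, gives $c'=c$. Hence (D) implies that $|\gamma_{\rm root}(c')|\le3\varepsilon$ when $c'\ne c$. Clearly $\gamma_{\rm root}(c)=1$.

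The window and the scratch registers of the root change only in its up step. Both before and after that step we have $|\Psi_{{\rm root},f_1}^{c'}|\le\varepsilon\Delta_0$, because $\omega\in\Omega_{c'}$ and $\mathbf{y}\in\mathcal{Y}_{c'}$. So R1 gives
\[
H_{c'}(\mathbf{y})-H_{c'}(\mathbf{x}(\omega))=t\gamma_{\rm root}(c')\pm(t+2)\varepsilon .
\]
Since $(4t+2)\varepsilon\le4q\varepsilon$, this is the required estimate in both cases. Lemma~\ref{lem:reg} supplies the probability bound.
\end{proof}

\end{document}
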